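\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Hk}{\mathscr H}
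\newcommand{\vF}{v_F}
\newcommand{\bj}{\mathbf j}
\newcommand{\bs}{\mathbf s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sm}{\mathsf m}
\newcommand{\sP}{\mathsf p}
\newcommand{\sr}{\mathsf r}
\newcommand{\su}{\mathsf u}
\newcommand{\sw}{\mathsf w}
\newcommand{\sR}{\mathsf R}
\newcommand{\sM}{\mathsf M}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\title[Fundamental lemmas for the Bump--Ginzburg comparison]{The unit and spherical Hecke fundamental lemmas\\ for the Bump--Ginzburg comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the fundamental lemma, for regular orbits and all spherical Hecke functions, which compares the Kuznetsov trace formulas of $\Sp_{2m}$ and of quasi-split $\SO_{2m}$ with the relative trace formula of $\GL_N$ attached to the Bump--Ginzburg period. The rank is arbitrary and the residual characteristic is odd. The period is an integral against two metaplectic theta functions, and we construct its orbital functions from Schr\"odinger models of the exceptional representation. Each side carries a Hankel transform. We show that the two transforms obey the same recursion in the rank, and we derive from the recursion an uncertainty principle which implies the fundamental lemma.
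\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper has two aims. One is to prove, in all ranks and for the whole spherical Hecke algebra, the fundamental lemma for the relative trace formula which describes functorial transfer from the symplectic and even orthogonal groups to general linear groups. The other is to show that the Hankel transforms of these groups are governed by a recursion in the rank, and that the recursion is rigid enough to force a fundamental lemma. Our starting point is the theorem of Mao and Wan \cite{MW1} for the odd orthogonal groups.

\subsection{The Bump--Ginzburg relative trace formula and its fundamental lemma}

Let $k$ be a number field, and let $\Theta,\Theta'$ be exceptional theta functions on the double cover of $\GL_N(\mathbb A_k)$ \cite{KP}. The product $\Theta\overline{\Theta'}$ is a function on $\GL_N(\mathbb A_k)$, and the \emph{Bump--Ginzburg period} of a cusp form is its integral against this product. It occurs in the residue of the symmetric square $L$-function at $s=1$ \cite{BG}. It is therefore the period attached to the lifts from $\Sp_{2m}$ when $N=2m+1$, and from the quasi-split groups $\SO_{2m}$ when $N=2m$.

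The relative trace formula for the pair (Bump--Ginzburg period, Whittaker period) is the Whittaker coefficient of a convolution of $\Theta\overline{\Theta'}$. Its regular terms are found as follows. Expand both theta functions along the last column. The Whittaker integral retains the pairs of frequencies whose difference is $(0,\dots,0,1)$. The pairs with a given first coordinate $a_1\ne0$ unfold against the first row, and leave the Whittaker coefficient of a product of two theta functions on $\GL_{N-2}$. Repeating this, one obtains parameters $a_1,a_2,\dots$. When $N$ is even the last step gives two frequencies $d$ and $d-1$, that is, a quadratic algebra $E=k[\sqrt{d(d-1)}]$ and an element of norm one and trace $4d-2$ in it. So the regular terms are indexed by the maximal torus of $\Sp_{2m}$, or of the group $\SO_{2m}^E$ of discriminant $E$, as are those of the Kuznetsov formula.

We work with the local form of this construction. Let $F$ be a $p$-adic field with $p\ne2$. Let $\theta_N$ be an unramified unitary exceptional representation, and put $\Omega_N=\theta_N\otimes\overline{\theta_N}$. For even $N$ fix an unramified, possibly split, quadratic algebra $E$. Put
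\[
T_{2m+1}=(F^\times)^m,\qquad T_{2m}=(F^\times)^{m-1}\times E^1 .
\]
Each vector of $\Omega_N$ has an orbital function on $T_N$ (\S\ref{ss:orbGL}). For a spherical function $h$ on $\GL_N(F)$, let $I_{\GL}(h)$ be the orbital function of $h(v^\circ\otimes\overline{v^\circ})$, where $v^\circ$ is the normalized spherical vector. For a spherical function $h'$ on $\Sp_{2m}(F)$ or $\SO^E_{2m}(F)$, let $I_{\cl}(h')$ be its normalized Kloosterman integral (\S\S\ref{ss:orbcl}--\ref{ss:hecke}). Let $b$ be the homomorphism of spherical Hecke algebras dual to the standard representation of the $L$-group. The fundamental lemma asserts that $I_{\GL}(h)=I_{\cl}(b(h))$.

\subsection{History and motivation}

Comparisons between a period and a Kuznetsov formula are the subject of a general conjecture of Mao, Wan and Zhang \cite{MWZ}, formulated in the framework of \cite{BZSV}. Mao and Wan \cite{MW1} proved the fundamental lemma for the Shalika period and $\SO_{2m+1}$. In their introduction they name the Bump--Ginzburg period among the cases to which they expect their strategy to extend. We know of no earlier proof in this case for general $N$.

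The case differs from that of the Shalika period in one essential respect. The representation $\Omega_N$ is not given as a space of functions on a variety, and there are no matrix coordinates in which to compute the Godement--Jacquet transform. The quotients of $\Omega_N$ were studied by Kable \cite{Kab} and Kaplan \cite{Kap}. For $N=2$ the comparison is close to the one in Venkatesh's thesis \cite{Ven}. For even $N$ the same pair of theta functions appears in a different trace formula, proposed by Mao and Wan \cite{MW2} for the orthogonal Gan--Gross--Prasad problem. They prove its unit fundamental lemma, and they too use a Heisenberg quotient of $\theta_N$.

\subsection{Main results}

\begin{theoremA}
Let $N\ge2$. For every spherical Hecke function $h$ on $\GL_N(F)$ and every $a\in T_N$,
\[
I_{\GL}(h)(a)=I_{\cl}\bigl(b(h)\bigr)(a).
\]
\end{theoremA}

No transfer factor appears. The simplest nontrivial instance is $N=3$, $h=1$, $|a|=q^{-1}$. There the theorem is the classical expression of a Kloosterman sum through the quadratic character of the residue field:
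\[
\sum_{s\in\mathbb F_q}\Bigl(\frac{s^2-1/4}{\mathbb F_q}\Bigr)\psi\Bigl(\frac sa\Bigr)=\sum_{x\in\mathbb F_q^\times}\psi\Bigl(\frac{x+x^{-1}}{4a}\Bigr).
\]

Theorem~A rests on two results about an explicit unitary operator $\cF_N$, which we call the Hankel transform. The first is \emph{Fourier compatibility} (Theorem~\ref{thm:compat}): on both sides, multiplication by the standard gamma factor induces $\cF_N$ on orbital functions. The second is an \emph{uncertainty principle} for $\cF_N$ (Theorem~\ref{thm:uncert}).

\subsection{The strategy and new ideas}

The idea of combining Fourier compatibility with an uncertainty principle is Jacquet's \cite{Jac}. From \cite{MW1} we take the use of all unramified twists at once, the Hilbert space defined by the stable Whittaker integral, the argument by unitary compression, and the integral over reflections together with its Gauss decomposition. The new points are the following.

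\smallskip\noindent\emph{(a) A recursion.} We define $\cF_N$ by
\[
\cF_N=\cT'\,\cM\,\cF_{N-2}\,\cM\,\cT^{-1},
\]
where $\cT,\cT'$ are Fourier transforms in one variable and $\cM$ is a phase. Each side is shown to satisfy this recursion, so only the cases $N=2,3$ have to be compared directly. The transform $\cF_3$ is a form of the symmetric square Hankel transform of Sakellaridis \cite{Sak}.

\smallskip\noindent\emph{(b) The linear side.} In place of the Godement--Jacquet transform we use the functional equations of Jacquet, Piatetski-Shapiro and Shalika for $\GL_N\times\GL_1$. They come in a family indexed by the number $j$ of auxiliary integrations. In the two Schr\"odinger models of $\theta_N$, the equation with $j=1$ for $\GL_N$ becomes the equation with $j=0$ for $\GL_{N-2}$. The metaplectic cocycle cancels at every step except the case $N=3$.

\smallskip\noindent\emph{(c) The classical side.} The recursion already holds on the Whittaker space, before passing to orbital functions. This gives unitarity, descent and the action on spherical vectors directly. Langlands--Shahidi theory is not needed.

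\smallskip\noindent\emph{(d) The uncertainty principle.} Suppose a function and its Hankel transform satisfy the support conditions of an unramified $L$-function. We show that its leading term in $a_1$ has the same property in lower rank, and that $|a_2|\le|a_1|$ on this leading term. By induction, such a function vanishes if it is supported on $|a_1|<1$. This argument takes the place of the spectral comparison in \cite[\S4]{MW1}. It needs no multiplicity one theorem or Plancherel formula for $\Omega_N$.

\subsection{What is not proved}

Our results are local, and they concern regular orbits and unramified data. We do not prove smooth transfer, we do not treat dyadic or archimedean places, and we obtain no new global theorem. For other approaches to the global questions behind this comparison, see the descent of \cite{GRS} and the recent preprint \cite{WC}.

\subsection{Structure of the paper}

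Section~\ref{sec:notation} defines the orbital functions and records their elementary properties. Section~\ref{sec:fourier} proves Fourier compatibility, except for the cases $N=2,3$, which are computed in Appendix~\ref{app}. Section~\ref{sec:FL} proves the uncertainty principle and Theorem~A.

\section{Notation and basic facts}\label{sec:notation}

\subsection{Fields, measures and the torus of regular orbits}

Let $F$ be a finite extension of $\mathbb Q_p$, $p\neq2$, with ring of integers $\cO$, uniformizer $\varpi$, valuation $\vF$, and residue field of order $q$. Fix an additive character $\psi$ of conductor $\cO$. On vector spaces and unipotent groups the integral points have volume one, and $d^\times x=dx/|x|$. Let $(a,b)$ be the Hilbert symbol and $\gamma_\psi(a)$ the Weil index of $\psi(ax^2)$. Then $\gamma_\psi(a)=1$ when $\vF(a)$ is even, $\overline{\gamma_\psi(a)}=\gamma_\psi(-a)$, and
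\begin{equation}\label{eq:weil}
\gamma_\psi(ab)=\gamma_\psi(a)\gamma_\psi(b)(a,b),\qquad
\sum_{x\in(\cO/\varpi)^\times}(x,\varpi)\psi(cx)=q^{1/2}\gamma_\psi(c)\quad(\vF(c)=-1).
\end{equation}

Throughout, $m=\lfloor N/2\rfloor$ and $n=N-2$. Fix $\tau\in\cO^\times$ and let $E=F[\sqrt\tau]$ be the quadratic \'etale algebra, with quadratic character $\eta$ and norm one group $E^1$. Put
\[
T_1=\{1\},\qquad T_2=E^1,\qquad T_N=F^\times\times T_n .
\]
We write a point of $T_N$ as $a=(a_1,a')$, and denote its coordinates in $F^\times$ by $a_1,a_2,\dots$. If $N$ is even and the last component is $\upsilon\in E^1$, we put
\[
a_m=\tfrac14\tr\upsilon .
\]
Let $H_N=L^2(T_N)$, for a Haar measure. For even $N$ let $H_N^+$ be the subspace fixed by $\upsilon\mapsto\upsilon^{-1}$. For odd $N$ let $H_N^+=H_N$.

For a Hilbert space $H$, let $\ell^2(H)$ be the space of square summable functions $\Phi:F^\times/\cO^\times\to H$. We identify $\Phi$ with the Fourier series $\sum_k\Phi(\varpi^k)\zeta^k$ on the unit circle, and we let $\chi$ be the unramified character with $\chi(\varpi)=\zeta$. Thus $\Phi(t)\mapsto\Phi(ty)$ is multiplication by $\chi(y)^{-1}$. For a function $\Phi$ on $F^\times$, we write $\Phi^\natural$ for its average over $\cO^\times$. Tate's formula, with the integral summed shell by shell, reads
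\begin{equation}\label{eq:tate}
\int_{F^\times}\psi(x)|x|^{1/2}\chi(x)^{-1}d^\times x=\gamma(\tfrac12,\chi,\psi)=\frac{1-q^{-1/2}\zeta}{1-q^{-1/2}\zeta^{-1}} .
\end{equation}

\subsection{The stable Whittaker integral and gamma factors}\label{ss:stable}

Let $(U,\psi_U)$ be a Whittaker datum of a quasi-split group, and let $\cV$ be a separable smooth representation with an invariant inner product. For a compact open subgroup $\Gamma\subset U$, let $e_\Gamma$ be the projection onto the $(\Gamma,\psi_U)$-eigenvectors. By \cite[Proposition~2.11]{LM}, if $w,w'$ are fixed by a compact open subgroup $J$, then
\[
B(w,w')=\vol(\Gamma)\ip{e_\Gamma w}{e_\Gamma w'}
\]
is the same for all $\Gamma$ containing a subgroup which depends only on $J$. In particular $B$ is bounded on $\cV^J$. As in \cite[\S2]{MW1}, let $\cR$ be the Hilbert space obtained from the semidefinite form $B$, and let $[w]$ be the class of $w$. Then $[uw]=\psi_U(u)[w]$ for $u\in U$.

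Now take the group $\GL_N(F)$, with $U_N$ the upper unitriangular group and $\psi_U(u)=\psi(\sum u_{i,i+1})$. Decompose the completion of $\cV$ as $\int^\oplus\Pi\otimes M_\Pi$. The form $B$ of an irreducible $\Pi$ factors through its twisted Jacquet module. So it is zero unless $\Pi$ is generic, and then it is $\lambda_\Pi\otimes\overline{\lambda_\Pi}$ for a Whittaker functional $\lambda_\Pi$. By Fubini's theorem, $[w]\mapsto((\lambda_\Pi\otimes1)w_\Pi)_\Pi$ embeds $\cR$ in the direct integral of the $M_\Pi$ over the generic unitary dual. The image is stable under bounded measurable functions of $\Pi$. Hence
\[
\cG=\text{multiplication by }\gamma(\tfrac12,\Pi\otimes\chi,\psi)
\]
is a unitary operator on $\ell^2(\cR)$.

For $w\in\cV$ and $0\le j\le N-2$, define functions $F^\times\to\cR$ by
\begin{align*}
Z_j(w)(t)&=|t|^{1-N/2}\int_{F^j}\left[\smat{t&&\\x&1_j&\\&&1_{N-1-j}}w\right]dx,\\
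\widetilde Z_j(w)(t)&=|t|^{1-N/2+j}\int_{F^{N-2-j}}\left[\smat{0&1_{N-1}\\t&(0_{j+1},\,y)}w\right]dy .
\end{align*}
For fixed $t$ the integrands have compact support \cite[Lemma~2.6]{JPSS}. Put $d(t)=\diag(t,1,\dots,1)$ and $\psi_U^0(u)=\psi(\sum_{i\ge2}u_{i,i+1})$.

\begin{lemma}\label{lem:JPSS}
\begin{enumerate}[label=(\alph*)]
\item If $Z_j(w)^\natural\in\ell^2(\cR)$, then $\widetilde Z_j(w)^\natural=\cG\,Z_j(w)^\natural$.
\item Every function in $C_c^\infty(F^\times)\otimes[\cV]$ is $Z_0(w)$ for some $w$ whose image in the $(U_N,\psi^0_U)$-coinvariants is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On the fiber at $\Pi$, the Mellin transforms of $Z_j(w)$ and $\widetilde Z_j(w)$ are the two sides of the functional equation with index $j$ for $\Pi\times\chi$ \cite[Theorem~2.7]{JPSS}, at $s=\frac12$. Both converge there, because the $L$-function of a generic unitary representation has no pole for $\Re s\ge\frac12$.

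(b) For $\Gamma$ large, $Z_0(e_\Gamma w)$ is $[w]$ times the characteristic function of an arbitrarily small open subgroup of $\cO^\times$. Moreover $e_\Gamma w$ dies in the $\psi_U^0$-coinvariants. Translate by the $d(t)$ and take linear combinations.
\end{proof}

\subsection{Exceptional representations}\label{ss:theta}

We use the double cover of $\GL_N(F)$ given by the block compatible cocycle of \cite{BLS}, with its section $\bs$; see \cite[\S1.2]{KM} for a summary. The cocycle is trivial on each $\GL_1$-block. On each $\GL_2$-block it is Kubota's cocycle
\begin{equation}\label{eq:kubota}
\sigma(g,g')=\Bigl(\frac{\mathbf x(gg')}{\mathbf x(g)},\frac{\mathbf x(gg')}{\mathbf x(g')\det g}\Bigr),\qquad
\mathbf x\smat{a&b\\c&d}=\begin{cases}c,&c\ne0,\\ d,&c=0.\end{cases}
\end{equation}
Elements $g,g'$ of disjoint blocks have commutator $(\det g,\det g')$. Unipotent subgroups have unique splittings, which are compatible with conjugation. The group $K_N=\GL_N(\cO)$ has a splitting which agrees with $\bs$ on diagonal matrices and with the unique splittings on unipotent subgroups. We use these splittings without comment.

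Let $\theta_N$ be an exceptional representation \cite{KP} with unitary central character and a nonzero $K_N$-fixed vector. It is unitarizable, and the fixed vector is unique up to a scalar. We use three known facts.
\begin{enumerate}[label=(E\arabic*)]
\item Exceptional representations are not generic for $N\ge3$ \cite[Theorem~I.3.5]{KP}. Their Jacquet modules are metaplectic tensor products of exceptional representations of the blocks \cite[\S5]{Kab}. Hence the Bernstein--Zelevinsky derivatives of $\theta_N$ of order at least $3$ vanish, whether they are taken at the right or at the left end of the diagonal.
\item For $N\ge3$ the normalized second derivative of $\theta_N$ is $|\det|^{-1/2}\theta_n$, where $\theta_n$ is a unitary exceptional representation \cite[\S5]{Kab}. Here $\theta_1$ is a genuine character, which we realize on $\C$.
\item Up to an unramified unitary twist, $\theta_2$ is the following Weil representation \cite{GPS}. Its space consists of the functions $v(x,d)$ on $F\times F^\times$ which are Schwartz in $x$ and satisfy $v(cx,d/c^2)=v(x,d)$. The cover of $\SL_2(F)$ acts on $v(\cdot,d)$ by the Weil representation of the form $x\mapsto dx^2$, and $\diag(1,a)$ acts by $v\mapsto|a|^{-1/4}v(x,d/a)$.
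\end{enumerate}
In (E3) the inner product is $\int v(1,d)\overline{v'(1,d)}\,|d|^{1/2}d^\times d$. The spherical vector $v_2^\circ(\cdot,d)$ is $\mathbf 1_\cO$ when $d$ is a unit, and is $0$ when $\vF(d)$ is odd.

Let $N\ge3$, and embed $\GL_n$ as the middle block of $\GL_N$. For a row $x\in F^n$ and a column $y\in F^n$ put
\[
u(x,y,r)=\begin{pmatrix}1&x&r\\&1_n&y\\&&1\end{pmatrix},\quad
\sm(a,x)=\bs\begin{pmatrix}a&x&\\&1_n&\\&&1\end{pmatrix},\quad
\sm'(y,a)=\bs\begin{pmatrix}1&&\\&1_n&y\\&&a\end{pmatrix}.
\]
In any $\GL_N$ with $N\ge2$, let $z(r)$ be the unipotent matrix whose only off-diagonal entry is $r$, in the upper right corner. Let $\theta_N^{\op}$ be the kernel of the map from $\theta_N$ to its $z(F)$-coinvariants.

\begin{lemma}[The two Schr\"odinger models]\label{lem:model}
There is a surjection $\bj:\theta_N\to\theta_n$ with the following properties.
\begin{enumerate}[label=(\alph*)]
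\item $\bj(gv)=\psi(r)|\det h|^{1/2}h\,\bj(v)$ for $g=\smat{1&0&r\\ *&h&*\\0&0&1}$.
\item The function $v(a,x)=\bj(\sm(a,x)v)$ on $F^\times\times F^n$ is locally constant with bounded support, and
\[
(u(x_0,y,r)v)(a,x)=\psi(ar+xy)\,v(a,x+ax_0).
\]
This identifies $\theta_N^{\op}$ with $C_c^\infty(F^\times\times F^n;\theta_n)$. After scaling, the inner product on this subspace is $\int\ip{v(a,x)}{v'(a,x)}\,d^\times a\,dx$.
\item The map $\bj'(v)=\int v(1,x)\,dx$ satisfies $\bj'(gv)=\psi(r)|\det h|^{-1/2}h\,\bj'(v)$ for $g=\smat{1&*&r\\0&h&0\\0&*&1}$. There are scalars $\kappa(a)$ with $|\kappa(a)|=|a|^{n/2}$ such that
\[
v[y,a]:=\bj'\bigl(\sm'(y,a)^{-1}v\bigr)=\kappa(a)|a|^{-n}\int v(a,x)\,\psi(-xy/a)\,dx .
\]
\item The image under $\bj$ of a nonzero $K_N$-fixed vector is a nonzero $K_n$-fixed vector.
\end{enumerate}
\end{lemma}

\begin{proof}
Under the unipotent group of the last column, $\theta_N$ is the space of compactly supported sections of an $\ell$-sheaf on the space of rows $\xi\in F^{N-1}$. Let $\bj$ be the projection to the stalk at $(1,0,\dots,0)$. After conjugation by a permutation matrix, this stalk is the unnormalized $\Phi^-(\theta_N)$ of \cite{BZ}. By (E1) the unipotent radical of the stabilizer acts trivially on it, and by (E2) it is $|\det|^{1/2}\theta_n$. This proves (a).

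The value $v(a,x)$ is the germ of $v$ at $\xi=(a,x)$, and $\theta_N^{\op}$ consists of the sections supported on $\xi_1\ne0$. Sections with disjoint supports are orthogonal, and $\GL_{N-1}(F)$ is transitive on the nonzero rows. So by Frobenius reciprocity the inner product comes from an invariant form on the irreducible stalk. This proves (b).

The map $\bj'$ factors through the coinvariants of the first row for the character $\psi(r)$. The entries $*$ of the last row act trivially on these coinvariants, by (E1) at the left end. The formula for $h$ follows from
\begin{equation}\label{eq:haction}
(hv)(a,x)=(a,\det h)\,|\det h|^{1/2}\,h\,v(a,xh).
\end{equation}
Let $\tilde e(a)=\sm'(0,a)^{-1}\sm(a,0)^{-1}$, a lift of $\diag(a^{-1},1_n,a^{-1})$. It acts on the stalk $\theta_n$ and commutes with the cover of $\GL_n(F)$. So it acts by a scalar $\kappa(a)$. Comparing the central characters of $\theta_N$ and $\theta_n$ gives $|\kappa(a)|=|a|^{n/2}$. Since
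\[
u(x,0,0)\,\sm'(y,a)^{-1}=\tilde e(a)\,\sm(a,ax)\,u(0,-y/a,0),
\]
we obtain the formula in (c).

A $K_N$-fixed vector $v$ is supported on $\xi\in\cO^{N-1}$. If $\bj(v)=0$, it is supported on $\varpi\cO^{N-1}$, and so it is fixed by $z(\varpi^{-1}\cO)$. This group and $K_N$ generate a group containing the whole cover of $\SL_N(F)$. As $\theta_N$ is genuine, $v=0$. This proves (d).
\end{proof}

We fix the maps $\bj$ and scale the inner products accordingly. Starting from $v_1^\circ=1$ and $v_2^\circ$, we normalize the spherical vectors by $\bj(v^\circ_N)=v^\circ_n$.

\subsection{Orbital functions on the general linear side}\label{ss:orbGL}

The space $\Omega_N=\theta_N\otimes\overline{\theta_N}$ is a representation of $\GL_N(F)$, and a unitary twist of $\theta_N$ does not change it. Let $B_N$, $\cR_N$, $\cG_N$ be the objects of \S\ref{ss:stable} for $\Omega_N$. Put $\Omega_N^{\op}=\theta_N^{\op}\otimes\overline{\theta_N^{\op}}$.

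For $N\geq3$, a row $\alpha\in F^n$ and a column $\beta\in F^n$, define $\sP^{\alpha,\beta}_a:\Omega_N\to\Omega_n$ by
\begin{equation}\label{eq:p}
\begin{aligned}
\sP_a^{\alpha,\beta}(v\otimes\overline{v'})&=|a|^{-(n+1)/2}\int v(a,x+\tfrac\alpha2)\otimes\overline{v'(a,x-\tfrac\alpha2)}\;\psi(-x\beta/a)\,dx\\
&=|a|^{-(n+1)/2}\int v[y+\tfrac\beta2,a]\otimes\overline{v'[y-\tfrac\beta2,a]}\;\psi(\alpha y/a)\,dy .
\end{aligned}
\end{equation}
The two expressions agree by Lemma~\ref{lem:model}(c) and Fourier inversion. By Lemma~\ref{lem:model}(b) and \eqref{eq:haction},
\begin{equation}\label{eq:pequiv}
\sP_a^{\alpha,\beta}\circ u(x,y,r)=\psi(x\beta+\alpha y)\,\sP^{\alpha,\beta}_a,\qquad
\sP_a^{\alpha,\beta}\circ h=h\circ\sP_a^{\alpha h,\,h^{-1}\beta}\quad(h\in\GL_n(F)).
\end{equation}
The map $w\mapsto(\sP^{\alpha,\beta}_aw)_a$ sends $\Omega_N^{\op}$ onto $C_c^\infty(F^\times;\Omega_n)$. Let $e_i$ and $e_i^*$ be the standard columns and rows, and put $\sP_a=\sP_a^{e_n^*,e_1}$.

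\begin{definition}\label{def:orbGL}
The \emph{orbital function} $O_{\GL}w$ of $w\in\Omega_N$ is defined by recursion. For $N=1$ it is $w\in\C$ itself. For $N=2$ and $k=x+x'\sqrt\tau\in E^\times$,
\[
O_{\GL}(v\otimes\overline{v'})(k/\bar k)=v\bigl(x,1/k\bar k\bigr)\,\overline{v'\bigl(x',\tau/k\bar k\bigr)} .
\]
For $N\ge3$,
\[
O_{\GL}w(a_1,a')=O_{\GL}(\sP_{a_1}w)(a').
\]
\end{definition}

The function $O_{\GL}w$ is locally constant on $T_N$. By \eqref{eq:pequiv}, evaluation at a point is a Whittaker functional on $\Omega_N$. For $N=2$ and $\upsilon\ne\pm1$ the value is $v(1,d)\overline{v'(1,d-1)}$ with $d=a_1+\frac12$. We note that
\begin{equation}\label{eq:zaction}
O_{\GL}\bigl((z(r)\otimes1)w\bigr)=\begin{cases}\psi(ra_1)\,O_{\GL}w,&N\ge3,\\ \psi(r(a_1+\frac12))\,O_{\GL}w,&N=2.\end{cases}
\end{equation}

\begin{lemma}[The open part]\label{lem:open}
Let $\cR^{\op}_N$ be the closure of $[\Omega_N^{\op}]$. For $N\ge3$, the map $[w]\mapsto([\sP_aw])_a$ extends to a map
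\[
\pr:\cR_N\to L^2(F^\times,d^\times a;\cR_n),
\]
which is unitary on $\cR_N^{\op}$ and zero on its orthogonal complement. For all $N$, and a suitable Haar measure on $E^1$, the map $O_{\GL}$ extends to a bounded map $\cR_N\to H_N^+$ with $O_{\GL}O_{\GL}^*=1$.
\end{lemma}

\begin{proof}
We claim that for $w\in\Omega_N$ and $w'\in\Omega_N^{\op}$,
\[
B_N(w,w')=\int B_n(\sP_aw,\sP_aw')\,d^\times a .
\]
Multiplication by the characteristic function of a compact open set of values of $\xi_1$ is an average of the operators $z(r)$. So it is self-adjoint and commutes with $U_N$. Applying it to both tensor factors, we may assume that $w\in\Omega_N^{\op}$.

View $w$ and $w'$ as functions of $(\xi,\xi')$. Integration of their matrix coefficient over the last column restricts them to $\xi-\xi'=(0,e_n^*)$, with the measure $|a|^{-2}da\,dx$. Integration over $u(x_0,0,0)$ then takes the Fourier coefficient in $x$ which appears in \eqref{eq:p}, with the Jacobian $|a|^{-n}$. The remaining stable integral over $U_n$ is $B_n$. This proves the claim. The first assertion follows, because $\Omega_N^{\op}$ maps onto $C_c^\infty(F^\times;\Omega_n)$.

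For $N=2$ the same argument gives the $L^2$ inner product on the line of pairs $(d,d-1)$, with density $|d(d-1)|^{-1/2}$. If $d=(\tr\upsilon+2)/4$, then $d(d-1)=(\upsilon-\bar\upsilon)^2/16$. So on the set $d(d-1)\in\tau F^{\times2}$ this measure is the image of a Haar measure of $E^1$. The second assertion follows by induction.
\end{proof}

\subsection{Orbital functions on the classical side}\label{ss:orbcl}

Put $\epsilon=(-1)^N$. We define $\epsilon$-symmetric spaces $V_N$. Let $V_1=0$, and let $V_2=E$ with $\ip xy=\frac14\tr(x\bar y)$. For $N\geq 3$ let
\[
V_N=Fe\oplus V_n\oplus Ff,
\]
where $e,f$ are isotropic, orthogonal to $V_n$, and $\ip ef=1$. We call $e$ the distinguished vector of $V_N$. The distinguished vector of $V_2$ is $1$. We write $e'$ for that of $V_n$.

Let $G'_N$ be the isometry group of $V_N$. Its identity component is $\Sp_{2m}(F)$ or $\SO^E_{2m}(F)$. Let $K'$ be the stabilizer, in the identity component, of the evident self-dual lattice. The group $T_N$ is a maximal torus, with $a_1$ acting on $e$ by $a_1$. For even $N$ let $\mathsf c\in G_N'$ be conjugation on $E$, extended by the identity. For odd $N$ let $\mathsf c=1$.

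For $x\in V_n$ and $c\in F$ define, with $v\in V_n$,
\[
\su(x,c):\quad e\mapsto e,\qquad v\mapsto v-\ip vx e,\qquad f\mapsto f+x+ce .
\]
For even $N$ we require $c=-\frac12\ip xx$. These elements form a group $R_N$, and $U'_N=U'_nR_N$ is a maximal unipotent subgroup. We define its generic character $\psi'$ by recursion, with
\[
\psi'(\su(x,c))=\psi(\ip{e'}x)\quad(N\ge4),\qquad\psi'(\su(0,c))=\psi(c/4)\quad(N=3).
\]
Let $\cV_N$ be the space of square integrable functions $W$ on $G_N'$ with $W(ug)=\psi'(u)W(g)$ and $W(\mathsf cg)=W(g)$. By restriction, it is the usual Whittaker space of the identity component. Let $\cC_N\subset\cV_N$ consist of the locally constant functions with compact support modulo $U'_N$.

Let $\sw(a)$ act by $e\mapsto af$, $f\mapsto\epsilon a^{-1}e$, and trivially on $V_n$. Put $\sr(a_1,a')=\sw(a_1)\sr(a')$ and $\sr(\upsilon)=\upsilon$. Put $\varrho_N=\lceil N/2\rceil-1$. Then the modulus character satisfies $\delta^{1/2}(a_1,a')=|a_1|^{\varrho_N}\delta^{1/2}(a')$. We normalize the measure so that
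\begin{equation}\label{eq:chart}
W\longmapsto\delta^{1/2}(a)\,W(\sr(a)u)
\end{equation}
is a unitary map from $\cV_N$ onto $L^2(T_N\times U'_N)$. The \emph{orbital function} of $W\in\cC_N$ is
\[
O_{\cl}W(a)=\delta^{1/2}(a)\int_{U'_N}W(\sr(a)u)\,\psi'(u)^{-1}du .
\]
The minors of the last rows of a matrix are bounded on the support of $W$. Hence $u$ stays in a compact set, locally uniformly in $a$, and $O_{\cl}W$ is locally constant.

\subsection{Hecke algebras and the basic functions}\label{ss:hecke}

Let $\Hk$ be the spherical Hecke algebra of $\GL_N(F)$. To a Satake parameter $z$ of the classical group we attach the unramified representation $\Pi_z$ of $\GL_N(F)$ with parameter
\[
(z_1^{\pm1},\dots,z_m^{\pm1},1),\qquad(z_1^{\pm1},\dots,z_m^{\pm1}),\qquad(z_1^{\pm1},\dots,z_{m-1}^{\pm1},1,-1)
\]
in the symplectic, split orthogonal and nonsplit orthogonal cases respectively. The Satake transform of $b(h)$ at $z$ is that of $h$ at $\Pi_z$. Let $W^\circ\in\cC_N$ be the $K'$-fixed function which is $1$ at the identity and whose restriction to the identity component is supported on $U'_NK'$. Put $w^\circ=v_N^\circ\otimes\overline{v_N^\circ}$, and
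\[
I_{\GL}(h)=O_{\GL}(hw^\circ),\qquad I_{\cl}(h')=O_{\cl}(h'W^\circ).
\]
To treat both sides at once we write $J_{\GL}(h)=I_{\GL}(h)$ and $J_{\cl}(h)=I_{\cl}(b(h))$, and we let $\bullet$ stand for either index. Put $\phi_{\bullet,N}=J_\bullet(1)$.

For a dominant cocharacter $\mu$ of the maximal split torus, let $W_\mu\in\cV_N^{K'}$ be the unit vector supported on the double coset of $\varpi^\mu$ and positive at $\varpi^\mu$. These vectors form an orthonormal basis. Let $\mathrm A$ denote the alternating sum over the Weyl group. By the Casselman--Shalika formula \cite{CS}, there is a regular dominant $\mu_1$ with the following property. Up to a constant factor in the norm,
\begin{equation}\label{eq:CS}
W_\mu\longmapsto\mathrm A(z^{\mu+\mu_1})/\mathrm A(z^{\mu_1})
\end{equation}
identifies $\cV_N^{K'}$ with the Weyl invariant functions of unitary $z$ which are square integrable for $|\mathrm A(z^{\mu_1})|^2dz$. The Hecke algebra acts by its Satake transform.

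\begin{lemma}[Descent]\label{lem:descent}
We have $\phi_{\bullet,1}=1$ and $\phi_{\bullet,2}=\mathbf 1_{E^1(\cO)}$. For $N\ge3$, the value $\phi_{\bullet,N}(a_1,a')$ is $0$ if $|a_1|>1$, and is $\phi_{\bullet,n}(a')$ if $|a_1|=1$.
\end{lemma}

\begin{proof}
Let $N=2$. If $\upsilon\in E^1(\cO)$, we may take $k$ to be a unit in Definition~\ref{def:orbGL}, and the value is $1$. Otherwise $|d|>1$, and the value is $0$.

Let $N\ge3$. The function $v_N^\circ(a,x)$ is supported on integral $(a,x)$, and it equals $\mathbf 1_{\cO^n}(x)v_n^\circ$ when $a$ is a unit. This settles the linear side. If $W^\circ$ is nonzero at $g=\sw(a_1)h\,\su(x,c)$ with $h\in G'_n$, then the linear form $\ip e{g\,\cdot}$ is integral. So $a_1$, $a_1x$ and $a_1c$ are integral. If $a_1$ is a unit, then $\sw(a_1)$ and $\su(x,c)$ preserve the lattice, and the value is $W^\circ(h)$.
\end{proof}

Let $h_k\in\Hk$ have as Satake transform the complete symmetric polynomial of degree $k$, and put $h_k^\vee(g)=h_k(g^{-1})$. The function $h_k$ is supported on the integral matrices whose determinant has valuation $k$.

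\begin{lemma}[Support]\label{lem:support}
On the supports of $J_\bullet(h_k)$ and $J_\bullet(h_k^\vee)$ we have $|a_1\cdots a_r|\le q^k$ for $1\le r\le m$.
\end{lemma}

\begin{proof}
\emph{The classical side.} The Satake transform is triangular. So $b(h_k)=b(h_k^\vee)$ is supported on double cosets $K'\varpi^\lambda K'$ with $\sum|\lambda_i|\le k$, on which all minors are at most $q^k$. Let $e^{(1)},\dots,e^{(m)}$ be the successive distinguished vectors. The minor $\det(\ip{e^{(i)}}{ge^{(j)}})_{i,j\le r}$ is invariant under $U'_N$ and $\mathsf c$ on both sides, and it equals $a_1\cdots a_r$ at $\sr(a)$.

\emph{The general linear side.} Let $A_r\subset U_N$ be the abelian group formed by the upper right $r\times r$ corner. Its characters are indexed by $r\times r$ matrices $X$. We claim that if $O_{\GL}(v\otimes\overline{v'})(a)\ne0$, then $v$ survives in the $(A_r,X)$-coinvariants for some $X$ with $\det X=\pm a_1\cdots a_r$. For even $N$, the coordinate $a_m$ is to be replaced here by $a_m+\frac12$.

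For $r=1$ the claim is \eqref{eq:zaction}. For $r>1$, induction gives a row $x$ and an $(A_{r-1},X')$-equivariant functional $\lambda$ on $\theta_n$ with $\lambda(v(a_1,x))\neq0$. Put $v_1=\sm(a_1,x)v$. Consider $\lambda(v_1(1,x'))$ as a function of $x'$ in the span of the last $r-1$ standard rows. It is a nonzero Schwartz function, so one of its Fourier coefficients is nonzero. By Lemma~\ref{lem:model}(b) and \eqref{eq:haction}, this coefficient is an $A_r$-equivariant functional of $v_1$, and its matrix has determinant $\pm\det X'$. Conjugation by $\sm(a_1,x)$ multiplies the determinant by $a_1$. The claim follows.

By the Iwasawa decomposition, $J_{\GL}(h_k)$ and $J_{\GL}(h_k^\vee)$ are combinations of functions $O_{\GL}(\varpi^\lambda w^\circ)$ with $\sum|\lambda_i|=k$. The vector $\varpi^\lambda v_N^\circ$ is fixed by $\varpi^\lambda A_r(\cO)\varpi^{-\lambda}$, which forces $|\det X|\le q^k$. The bound for $r=m-1$ allows us to pass from $a_m+\frac12$ to $a_m$.
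\end{proof}

\section{Fourier compatibility}\label{sec:fourier}

We define the Hankel transform and state the result in \S\ref{ss:hankel}. The general linear side is treated in \S\ref{ss:GL} and the classical side in \S\ref{ss:cl}. Both proofs are inductions on $N$ in steps of two, and both start from Appendix~\ref{app}.

\subsection{The Hankel transform and the main result}\label{ss:hankel}

For $N\ge3$ define operators on $\ell^2(H_N)$ by
\begin{align*}
(\cT\Psi)(t,a,a')&=\int_{F^\times}\psi(-s/a)\,|s/a|^{1/2}\,\Psi(ta/s,\,s,\,a')\,d^\times s,\\
(\cT'\Psi)(t,a,a')&=\int_{F^\times}\psi(s/a)\,|s/a|^{1/2}\,\Psi(ts/a,\,s,\,a')\,d^\times s .
\end{align*}
These are Fourier transforms. Indeed, for fixed $r$,
\begin{equation}\label{eq:isfourier}
|a|^{1/2}(\cT\Psi)(r/a,a)=\int_F\psi(-s/a)\;|s|^{-1/2}\Psi(r/s,s)\,ds ,
\end{equation}
and there is a similar formula for $\cT'$ with $r=a/t$ fixed. So both are unitary. They make sense for functions with values in any Hilbert space.

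For $N\ge4$ let $\cM$ be multiplication of $\Psi(t,s,a')$ by $\psi(a_2/s)$. For $D\in F^\times$ define a function of $\zeta$ of absolute value one by
\begin{equation}\label{eq:m}
\fm(D)=\begin{cases}\zeta^{-\vF(D)}\dfrac{1-(D,\varpi)q^{-1/2}\zeta}{1-(D,\varpi)q^{-1/2}\zeta^{-1}},&\vF(D)\text{ even},\\[8pt] \zeta^{1-\vF(D)},&\vF(D)\text{ odd}.\end{cases}
\end{equation}

\begin{definition}\label{def:hankel}
The \emph{Hankel transform} $\cF_N$ on $\ell^2(H_N)$ is given by
\begin{align*}
(\cF_2\Phi)(t,\upsilon)&=\int_E\psi(\tr x)\,|x\bar x|^{-1/2}\,\Phi(t\,x\bar x,\ \upsilon x/\bar x)\,dx,\\
\cF_3&=\cT'\circ\chi(s^2)\,\fm(s^2-\tfrac14)\circ\cT^{-1},\\
\cF_N&=\cT'\,\cM\,\cF_n\,\cM\,\cT^{-1}\qquad(N\ge4).
\end{align*}
\end{definition}

The first formula applies to test functions. It is a convolution whose multiplier is a Tate gamma factor of $E$ at $\frac12$. Hence every $\cF_N$ is unitary, commutes with multiplication by $\zeta$, and preserves $\ell^2(H_N^+)$.

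\begin{theorem}[Fourier compatibility]\label{thm:compat}
Let $N\ge2$.
\begin{enumerate}[label=(\roman*)]
\item $O_{\GL}\,\cG_N=\cF_N\,O_{\GL}$ on $\ell^2(\cR_N)$.
\item The map $O_{\cl}$ extends to a bounded map $\cV_N^{K'}\to H_N$. If $\cG'$ denotes multiplication by $\gamma(\frac12,\Pi_z\otimes\chi,\psi)$ on $\ell^2(\cV_N^{K'})$, then $O_{\cl}\,\cG'=\cF_N\,O_{\cl}$.
\end{enumerate}
\end{theorem}

\subsection{The general linear side}\label{ss:GL}

Let $N\ge4$. The operator $z(1/s)\otimes1$ on $\Omega_n$ is unitary and commutes with $U_n$. So it acts unitarily on $\cR_n$. Let $M_s$ be this operator, multiplied by $\psi(-1/2s)$ if $n=2$. By \eqref{eq:zaction}, the map $O_{\GL}$ turns $M_s$ into multiplication by $\psi(a_2/s)$. Let $M$ be the operator which acts on functions of $s$ by $M_s$. Theorem~\ref{thm:compat}(i) then follows by induction from \S\ref{app:GL} and the next proposition.

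\begin{proposition}\label{prop:GLrec}
For $N\ge4$, one has $\pr\circ\,\cG_N=\cT'M\,\cG_n\,M\,\cT^{-1}\circ\pr$.
\end{proposition}

\begin{proof}
Let $\pi$ be the permutation matrix of the transposition $(12)$. For $w\in\Omega_N^{\op}$ put $Z=Z_1(\pi w)$ and $\widetilde Z=\widetilde Z_1(\pi w)$. Multiplying out the matrices gives
\[
Z(t)=|t|^{-n/2}\int_F[g(t,x)w]\,dx,\qquad
\widetilde Z(t)=|t|^{1-n/2}\int_{F^{n-2}}\int_F[g'(y)\,C(t,y')\,w]\,dy\,dy',
\]
where
\[
g(t,x)=\diag\left(\smat{0&t\\1&x},1_n\right),\quad g'(y)=\diag\left(1_n,\smat{0&1\\1&y}\right),\quad C(t,y')=\smat{0&1_{n-1}\\t&(0,\,y')}\in\GL_n(F).
\]
Put $w_s=\sP_s^{e_n^*,e_2}w\in\Omega_n$. We shall express $Z$ and $\widetilde Z$ through the functions $Z_0(w_s)$ and $\widetilde Z_0(w_s)$ for $\GL_n$.

\smallskip\emph{Step 1: the function $Z$.} We use the first model. For $X\in F^n$ with $s=X_1\ne0$, put $Y=(at+xs,X_2,\dots,X_n)$. Then
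\[
\sm(a,X)\,g(t,x)=p\,\sm(s,Y),\qquad p=\smat{1&0&0\\ s^{-1}e_1&h&0\\0&0&1},
\]
where $h$ is the identity matrix with its first row replaced by $-(at,Y_2,\dots,Y_n)/s$. We choose the lift of $p$ so that this identity holds in the cover.

Replacing $X$ by $X+e_n^*$ multiplies the left side on the left by $u(e_n^*,0,0)$, and
\[
u(e_n^*,0,0)\,p=z(-1/s)\,p\,u(e_n^*,0,0),\qquad z(-1/s)\in\GL_n(F).
\]
This relation also holds in the cover, because it is a conjugation formula in the unipotent group of column $N-1$, which $p$ normalizes. So the same lift of $p$ occurs in both tensor factors, and its sign cancels. With $g=g(t,x)$, Lemma~\ref{lem:model}(a) gives
\[
(gv)(a,X+e_n^*)\otimes\overline{(gv')(a,X)}=|at/s|\;(z(-1/s)\otimes1)\;h\Bigl(v(s,Y+e_n^*)\otimes\overline{v'(s,Y)}\Bigr).
\]
In $\cR_n$ we have $[h\,\cdot\,]=\psi(-Y_2/s)[d(-at/s)\,\cdot\,]$. Multiply by $\psi(-X_1/a)$ and integrate, using $dx\,dX=d^\times s\,dY$. The integrand has compact support in $(s,Y)$. The integral over $Y$ is $|s|^{(n+1)/2}w_s$, times $\psi(1/2s)$ if $n=2$. Collecting the absolute values, we get
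\begin{equation}\label{eq:step1}
(\pr Z(t))(a)=\int\psi(-s/a)\,|s/a|^{1/2}\,M_s^{-1}\,Z_0(w_s)(-ta/s)\,d^\times s .
\end{equation}

\smallskip\emph{Step 2: the function $\widetilde Z$.} We use the second model. For a column $X$ with $s=X_n\neq0$, put $Y=(X_1,\dots,X_{n-1},a-ys)$. Then
\[
g'(y)^{-1}\sm'(X,a)=\sm'(Y,s)\,p',\qquad p'=\smat{1&0&0\\0&k&0\\0&s^{-1}e_n^*&1},
\]
where $k$ is the identity matrix with its last column replaced by $-(Y_1,\dots,Y_{n-1},a)/s$. Replacing $X$ by $X+e_1$ replaces $Y$ by $Y+e_1$ and $p'$ by $p'z(-1/s)$. This holds in the cover, as a conjugation formula in the unipotent group of row $2$. With $g'=g'(y)$, Lemma~\ref{lem:model}(c) gives
\[
(g'v)[X+e_1,a]\otimes\overline{(g'v')[X,a]}=|a/s|\;(z(1/s)\otimes1)\;k^{-1}\Bigl(v[Y+e_1,s]\otimes\overline{v'[Y,s]}\Bigr).
\]
In $\cR_n$ we have $[k^{-1}\cdot\,]=\psi(Y_{n-1}/s)[d'\,\cdot\,]$, where $d'=\diag(1_{n-1},-s/a)$. By the second formula in \eqref{eq:p},
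\[
\int_F[\sP_a\,g'(y)w]\,dy=\int\psi(s/a)\,|s/a|^{(n-1)/2}\,M_s\bigl[d'\,\sP_s^{e_{n-1}^*,e_1}w\bigr]\,d^\times s .
\]
Now replace $w$ by $Cw$, where $C=C(t,y')$. Since $e_{n-1}^*C=e_n^*$ and $C^{-1}e_1=e_2$, formula \eqref{eq:pequiv} gives $\sP_s^{e_{n-1}^*,e_1}Cw=Cw_s$. Also $d'C(t,y')=C(-ts/a,-sy'/a)$. Integrating over $y'$, we get
\begin{equation}\label{eq:step2}
(\pr\widetilde Z(t))(a)=\int\psi(s/a)\,|s/a|^{1/2}\,M_s\,\widetilde Z_0(w_s)(-ts/a)\,d^\times s .
\end{equation}

\smallskip\emph{Step 3: a choice of $w$.} Let $\Psi\in C_c^\infty(F^\times\times F^\times)\otimes[\Omega_n]$. By Lemma~\ref{lem:JPSS}(b) we can choose $w$ so that $Z_0(w_s)(t)=\Psi(t,s)$ and every $w_s$ dies in the $(U_n,\psi_U^0)$-coinvariants. We claim that then $Z(t)\in[\Omega_N^{\op}]$ for every $t$.

For $L\subset F$ a large ball, $Z(t)$ is a multiple of $[\pi w']$, where
\[
w'=d(t)\int_Lu(xe_1^*,0,0)\,w\,dx\in\Omega_N^{\op},\qquad d(t)\in\GL_n(F).
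\]
It suffices to show that $\pi w'$ dies in the $(U_N,\psi_U)$-coinvariants of $\Omega_N/\Omega_N^{\op}$. For this quotient, taking coinvariants under the last column means restricting to the pairs $(\xi,\xi')$ with $\xi-\xi'=(0,e_n^*)$ and $\xi_1=0$.

Conjugate by $\pi$. We must then restrict $w'$ to the points $(s,Y)$ with $Y_1=0$, and take coinvariants under $\pi U_N\pi$. This group contains the $u(x,0,0)$ with $x_1=0$, on which the character is $\psi(x_2)$. Their coinvariants are given by integration over $Y$ against $\psi(-Y_2/s)$. This sends $w'$ to a function whose value at $s$ is a multiple of $d(t)w_s$. The group also contains $U_n$, on which the character is $\psi^0_U$. The vector $d(t)w_s$ dies in these coinvariants, and the claim follows.

\smallskip\emph{Step 4: conclusion.} By Step~3, Lemma~\ref{lem:open} and \eqref{eq:step1}, the function $Z^\natural$ lies in $\ell^2(\cR_N^{\op})$ and $\pr Z^\natural=\cT M^{-1}\Psi^\natural$. Apply Lemma~\ref{lem:JPSS}(a) with $j=1$ to $\GL_N$ and with $j=0$ to $\GL_n$. Then \eqref{eq:step2} becomes
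\[
\pr\cG_NZ^\natural=\cT'M\,\cG_n\Psi^\natural .
\]
The functions $\Psi^\natural$ are dense. So the compression of $\cG_N$ to $\ell^2(\cR_N^{\op})$ is the unitary operator $\cT'M\cG_nM\cT^{-1}$. If a unitary operator has a unitary compression to a closed subspace, then it maps the subspace onto itself, by comparison of norms. It then commutes with the orthogonal projection. This proves the proposition.
\end{proof}

\subsection{The classical side}\label{ss:cl}

\subsubsection{The reflection integral}

Let $\Lambda_N$ be the set of pairs $(\omega,y)\in V_N\times F^\times$ with $\ip e\omega=1$, where $e$ is the distinguished vector. For even $N$ we also require $y=\frac12\ip\omega\omega$. Its measure $d\Lambda_N$ is $d\omega$ for even $N$ and $d\omega\,dy$ for odd $N$. Put
\[
r_{\omega,y}\,v=v-\frac{\ip\omega v}{y}\,\omega .
\]
This is a reflection for even $N$ and a transvection for odd $N$.

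Let $\mathbf C_N\subset\ell^2(\cV_N)$ be the space of finitely supported functions with values in $\cC_N$. Following the construction of \cite[\S3]{MW1} for $\SO_{2m+1}$, we put, for $W\in\mathbf C_N$,
\[
(\sR_NW)(t,g)=\int_{\Lambda_N}W(ty,\,-r_{\omega,y}\,g)\,|y|^{-\varrho_N-1/2}\,d\Lambda_N .
\]
The integrand has compact support. Indeed $y$ stays in a compact subset of $F^\times$, and the linear form $\ip e{r_{\omega,y}\,\cdot}=\ip e\cdot-\ip\omega\cdot/y$ is bounded. Since $gr_{\omega,y}g^{-1}=r_{g\omega,y}$, the function $\sR_NW$ has the same left equivariance as $W$. The operator $\sR_N$ commutes with right translations.

\begin{lemma}[One step of the Gauss decomposition]\label{lem:gauss}
Let $N\ge3$. Write $\omega=xe+\omega'+f$ and $y'=y-x$, and assume that $y'\ne0$. For $h\in G'_n$,
\[
-r_{\omega,y}\,\sw(a)\,h=\su\Bigl(-\frac{x\omega'}{y'},-\frac{x^2}{y'}\Bigr)\;\sw(b)\,h'\;\su\Bigl(\frac{\epsilon\,h^{-1}\omega'}{ay'},\frac1{aby}\Bigr),
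\]
where $b=-ay'/y$ and $h'=-r_{\omega',y'}\,h$.
\end{lemma}

\begin{proof}
An element $g$ with $\ip e{ge}\ne0$ is uniquely $\su(x_1,c_1)\sw(b)h'\su(x_2,c_2)$. The factors are determined by
\[
ge=b(f+x_1+c_1e),\qquad\ip e{gv}=-b\ip v{x_2}\quad(v\in V_n),\qquad\ip e{gf}=bc_2,
\]
and $h'v$ is the $V_n$-component of $gv-b^{-1}\ip e{gv}ge$. For $g=-r_{\omega,y}\sw(a)h$ we have
\[
ge=-a\Bigl(f-\frac xy\omega\Bigr),\qquad gv=-hv+\frac{\ip{\omega'}{hv}}y\omega,\qquad\ip e{gf}=\frac1{ay}.
\]
Substituting these values gives the formula.
\end{proof}

\subsubsection{The recursion on the Whittaker space}

Fix a regular dominant cocharacter $\mu_0$. For $k\ge0$ put $\Gamma_k=\varpi^{-k\mu_0}U'_N(\cO)\varpi^{k\mu_0}$. These groups exhaust $U'_N$. For $\vartheta\in\{\psi',1\}$ define an isometry $i_k^\vartheta:H_N\to\cV_N$, in the coordinates \eqref{eq:chart}, by
\[
i_k^\vartheta f=\vol(\Gamma_k)^{-1/2}\,f\otimes\vartheta\,\mathbf 1_{\Gamma_k}.
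\]
Put $\cF_N^{\psi'}=\cF_N$. Let $\cF_N^1$ be the operator obtained from Definition~\ref{def:hankel} by replacing $\cM$ by $1$ and $s^2-\frac14$ by $s^2$.

\begin{proposition}\label{prop:clrec}
For $N\ge2$ there is a unitary operator $\cU_N$ on $\ell^2(\cV_N)$, commuting with multiplication by $\zeta$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $(1-q^{-1}\zeta^{-2})\,\cU_NW=\sR_N(1-\zeta^2)W$ for $W\in\mathbf C_N$. In particular $\cU_N$ commutes with right translations.
\item For both choices of $\vartheta$, the operators $\cU_N\,i_k^\vartheta-i_k^\vartheta\,\cF_N^\vartheta$ tend strongly to $0$ as $k\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $N\ge3$ it suffices to prove (a) when $W$ is supported on $\ip e{ge}\ne0$. Indeed, truncate a general $W$ to $|\ip e{ge}|\ge q^{-j}$. As $j\to\infty$ the left side of (a) converges in norm, and the right side converges pointwise on the open cell by dominated convergence.

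The cases $N=2,3$ are in \S\ref{app:cl}. Let $N\ge4$, and write
\[
W(t;a,h,u)=|a|^{\varrho_N}W(t,\sw(a)hu)\qquad(h\in G_n',\ u\in R_N).
\]
This identifies $\cV_N$ with $L^2(F^\times\times R_N;\cV_n)$. Put $\su_s(h)=\su(\epsilon h^{-1}e'/s,\,c)$, where $c=0$ for odd $N$ and $c$ is the forced value for even $N$. Define a unitary operator by
\[
(\sM W)(t;s,h,u)=W(t;s,h,\su_s(h)u),
\]
and put
\[
\cU_N=\cT'\,\sM\,\cU_n\,\sM\,\cT^{-1}.
\]

(a) In Lemma~\ref{lem:gauss}, put
\[
\lambda=\ip{e'}{\omega'},\qquad s=a\lambda,\qquad\omega'=\lambda\omega_1,\qquad y'=\lambda^2y_1 .
\]
Outside a null set, $(b,s,\omega_1,y_1)\in F^\times\times F^\times\times\Lambda_n$ are coordinates on $\Lambda_N$. In them,
\[
y=-s^2y_1/ab,\qquad h'=-r_{\omega_1,y_1}h .
\]
Since $x/y'=-1-a/b$, the value of $\psi'$ on the left unipotent factor is $\psi(s/a+s/b)$.

Next, $r_{\omega_1,y_1}^{-1}e'=e'-\omega_1/y_1$. Hence
\[
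h'^{-1}e'+h^{-1}e'=h^{-1}\omega_1/y_1 .
\]
The group law is $\su(x,c)\su(x',c')=\su(x+x',c+c'-\ip{x'}x)$. For odd $N$ we have $\ip{h^{-1}e'}{h'^{-1}e'}=1/y_1$. It follows in both cases that the right unipotent factor is $\su_s(h')\su_s(h)$.

Finally, $dx=|y|\,d^\times b$, and the measure in the variables $\omega',y'$ is $|\lambda|^{2\varrho_N}d^\times s\,d\Lambda_n$. Altogether,
\begin{multline*}
(\sR_NW)(t;a,h,u)=\int\psi\Bigl(\frac sa+\frac sb\Bigr)\frac{|s|}{|ab|^{1/2}}\\
\times W\Bigl(\frac{ts^2y_1}{ab};\,b,\,h',\,\su_s(h')\su_s(h)u\Bigr)\,|y_1|^{-\varrho_n-1/2}\,d^\times b\,d^\times s\,d\Lambda_n .
\end{multline*}
Restrict this absolutely convergent integral to $|\vF(s)|\le j$, and let $\mathbf 1_j$ be the corresponding cutoff. By Fubini's theorem the result is $\cT'\mathbf 1_j\sM\sR_n\sM\cT^{-1}W$. For fixed $(s,u)$ the function $\sM\cT^{-1}W$ lies in $\mathbf C_n$. So we may replace $W$ by $(1-\zeta^2)W$ and apply (a) for $n$. Now let $j\to\infty$. One side converges pointwise and the other in norm. This gives (a) for $N$.

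(b) It suffices to check the corresponding property for each of the five unitary factors. The operators $\cT^{-1}$ and $\cT'$ commute with $i_k^\vartheta$. For $\cU_n$ we use the induction hypothesis, since $\Gamma_k=(\Gamma_k\cap U'_n)(\Gamma_k\cap R_N)$.

For $\sM$, let $h=\sr(a')u'$ with $u'\in\Gamma_k\cap U'_n$. Then
\[
\su_s(h)=u'^{-1}\su_s(\sr(a'))\,u',\qquad\psi'(\su_s(h))=\psi(\ip{e'}{he'}/s)=\psi(a_2/s).
\]
So $\sM i_k^{\psi'}f=i_k^{\psi'}\cM f$ and $\sM i_k^1f=i_k^1f$ at every point $(s,a')$ with $\su_s(\sr(a'))\in\Gamma_k$. These points exhaust $T_N$ as $k\to\infty$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:compat}(ii)}

The character $\vartheta=\psi'$ gives the descent, and the character $\vartheta=1$ gives the spectral action.

\smallskip\noindent\emph{Descent.} Write $i_k=i_k^{\psi'}$, and put $O_k=\vol(\Gamma_k)^{1/2}i_k^*$. This is the orbital integral restricted to $\Gamma_k$. We have $i_k^*=i_k^*e_{\Gamma_k}$, and the operators $\vol(\Gamma_k)^{1/2}e_{\Gamma_k}$ are uniformly bounded on $\cV_N^{K'}$ by \S\ref{ss:stable}. So the $O_k$ are uniformly bounded there. They converge pointwise to $O_{\cl}$ on $\cC_N^{K'}$. Hence $O_{\cl}$ extends to a bounded operator on $\cV_N^{K'}$, which is the weak limit of the $O_k$.

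The operator $\cU_N$ commutes with $e_{\Gamma_k}$. For $W\in\ell^2(\cV_N^{K'})$ and $f\in\ell^2(H_N)$, we therefore have
\[
\ip{O_k\cU_NW-\cF_NO_kW}{f}=\bigl\langle\vol(\Gamma_k)^{1/2}e_{\Gamma_k}W,\ (\cU_N^{-1}i_k-i_k\cF_N^{-1})f\bigr\rangle .
\]
This tends to $0$ by Proposition~\ref{prop:clrec}(b). Thus $O_{\cl}\,\cU_N=\cF_NO_{\cl}$ on $\ell^2(\cV_N^{K'})$.

\smallskip\noindent\emph{Spectral action.} It remains to show that $\cU_N=\cG'$ on this space. The operator $\cU_N$ commutes with the Hecke algebra and with $\zeta$. So in the model \eqref{eq:CS} it is multiplication by a bounded Weyl invariant function $g(z,\zeta)$. Let $\mu=k\mu_0$. By the Riemann--Lebesgue lemma, as $k\to\infty$,
\[
\ip{\cU_NW_\mu}{\zeta^jW_{\mu+\nu}}\longrightarrow\text{the coefficient of }z^\nu\zeta^j\text{ in }g .
\]

The operator $\cF_N^1$ commutes with translations of $T_N$. By \eqref{eq:tate}, on the unramified character with parameter $z$, the factors $\cT^{-1}$ and $\cT'$ act by the Tate gamma factors of $\zeta z_1$ and $\zeta z_1^{-1}$. The middle factor $\chi(s^2)\fm(s^2)$ of $\cF_3^1$ is the Tate gamma factor of $\zeta$. The multiplier of $\cF_2$ is the product of those of $\zeta z_m^{\pm1}$ if $E$ is split, and of those of $\pm\zeta$ if $E$ is a field. So the multiplier of $\cF_N^1$ is $\gamma(\frac12,\Pi_z\otimes\chi,\psi)$. It is unchanged when any $z_i$ is inverted.

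Let $f_\nu$ be the characteristic function of $\varpi^{-\nu}T_N(\cO)$. Right translation by $\varpi^\mu$ takes $i_k^1f_\nu$ to $i_0^1f_{\mu+\nu}$. Averaging over $K'$ takes $i_0^1f_\nu$ to $cW_\nu$ if $\nu$ is dominant, and to $0$ otherwise, with a constant $c>0$. In the split even case the sign of the last coordinate of $\nu$ may be reversed here, which is harmless by the symmetry just noted. Apply these two operations to $\cU_Ni_k^1f_0-i_k^1\cF_N^1f_0$, which tends to $0$. We find that the limit above is also the coefficient of $z^\nu\zeta^j$ in $\gamma(\frac12,\Pi_z\otimes\chi,\psi)$. Hence $g$ is this gamma factor. \qed

\section{The fundamental lemmas}\label{sec:FL}

We attach to each side the generating series of the orbital functions of the $h_k$. By Fourier compatibility, the series and its Hankel transform are supported on opposite sides of $|t|=1$. We show that such a series is determined by very little data.

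\subsection{Unramified vectors}

\begin{definition}
A function $\Phi\in\ell^2(H_N^+)$ is \emph{unramified} if $\Phi(t)=0$ for $|t|>1$ and $(\cF_N\Phi)(t)=0$ for $|t|<1$. It has \emph{bounded support} if, for $1\le r\le m$, the function $|t\,a_1\cdots a_r|$ is bounded on the support of $\Phi$ and $|t^{-1}a_1\cdots a_r|$ is bounded on the support of $\cF_N\Phi$.
\end{definition}

\begin{lemma}\label{lem:conductor}
If $\Phi$ is unramified, then $(\cF_N\Phi)(1)=\Phi(1)$. If moreover $\Phi(1)=0$, then $\Phi=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:open} and Theorem~\ref{thm:compat}(i), the isometry $O_{\GL}^*$ intertwines $\cF_N$ with $\cG_N$. So we may argue on the fiber at a generic unitary representation $\Pi$, of conductor exponent $c\ge0$. There
\[
\frac{\cG_N\Phi}{L(\frac12,\Pi^\vee\otimes\chi^{-1})}=\varepsilon(\tfrac12,\Pi,\psi)\,\zeta^{c}\,\frac{\Phi}{L(\frac12,\Pi\otimes\chi)} .
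\]
The inverse $L$-factors are polynomials with constant term $1$, in $\zeta^{-1}$ on the left and in $\zeta$ on the right. So the left side involves only powers $\zeta^k$ with $k\le0$, and the right side only powers with $k\ge c$. If $c>0$, both sides vanish. If $c=0$, then $\varepsilon(\frac12,\Pi,\psi)=1$ and both sides are constant. The constant is the value at $t=1$ of $\Phi$, and also of $\cG_N\Phi$.
\end{proof}

\begin{lemma}\label{lem:series}
For $h\in\Hk$, the series
\[
\Phi_{\bullet,h}=\sum_{k\ge0}q^{-k/2}J_\bullet(h_kh)\,\zeta^k
\]
is an unramified element of $\ell^2(H_N^+)$. For $h=1$ it has bounded support.
\end{lemma}

\begin{proof}
On an unramified representation $\Pi$, the series $\sum q^{-k/2}h_k\zeta^k$ acts on the spherical vector by $L(\frac12,\Pi\otimes\chi)$. On the classical side $\Pi=\Pi_z$ is tempered, and this function is bounded. So the series $\sum q^{-k/2}b(h_kh)W^\circ\zeta^k$ lies in $\ell^2(\cV_N^{K'})$. Its terms are right invariant under $\mathsf c$, so their orbital functions lie in $H_N^+$.

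On the linear side, let $\Pi$ be generic, unitary and unramified. Its form $B$ on a unit spherical vector is a constant times $L(1,\Pi\times\Pi^\vee)^{-1}$ \cite[Proposition~2.14]{LM}. By Cauchy's identity, $\sum_kq^{-k}|h_k(\Pi)|^2\le L(1,\Pi\times\Pi^\vee)$. So the series $\sum q^{-k/2}[h_khw^\circ]\zeta^k$ lies in $\ell^2(\cR_N)$.

The gamma factor turns $L(\frac12,\Pi\otimes\chi)$ into $L(\frac12,\Pi^\vee\otimes\chi^{-1})$. By Theorem~\ref{thm:compat},
\[
\cF_N\Phi_{\bullet,h}=\sum_{k\ge0}q^{-k/2}J_\bullet(h_k^\vee h)\,\zeta^{-k}.
\]
Thus $\Phi_{\bullet,h}$ is unramified. The last assertion is Lemma~\ref{lem:support}.
\end{proof}

\subsection{The uncertainty principle}

\begin{theorem}\label{thm:uncert}
Let $N\ge2$, and let $\Phi\in\ell^2(H_N^+)$ be unramified with bounded support. If $\Phi(1)$ vanishes on $|a_1|\ge1$, then $\Phi=0$.
\end{theorem}

\begin{proof}
\emph{The case $N=2$.} Let $\nu$ be a character of $E^1$ which is nontrivial on $E^1(\cO)$. Then $x\mapsto\nu(x/\bar x)$ is a ramified character of $E^\times$, and in the split case both of its components are ramified. So the multiplier of $\cF_2$ at $\nu$ is a constant times a positive power of $\zeta$. Hence an unramified $\Phi$ is invariant under $E^1(\cO)$. Every coset of $E^1(\cO)$ meets $\{|\tr\upsilon|\ge1\}$ in a nonempty open set. So $\Phi(1)=0$, and Lemma~\ref{lem:conductor} gives $\Phi=0$.

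\smallskip\emph{The leading term.} Let $N\ge3$ and suppose that $\Phi\ne0$. Let $\rho$ be the largest value taken by $|ta_1|$ on the support of $\Phi$, or by $|a_1/t|$ on the support of $\cF_N\Phi$. Put
\[
\Psi^0=\cT^{-1}\Phi,\qquad\Psi^1=\cT'^{-1}\cF_N\Phi .
\]
Then $\Psi^0(t,s)$ is supported on $|ts|\le\rho$, and $\Psi^1(t,s)$ on $|s/t|\le\rho$. Choose $r$ with $|r|=\rho$, and consider the $H_n^+$-valued functions
\[
f^0(s)=|s|^{-1/2}\Psi^0(r/s,s),\qquad f^1(s)=|s|^{-1/2}\Psi^1(s/r,s).
\]
They are not both zero. By \eqref{eq:isfourier}, the Fourier transform of $f^0$ at $-1/a$ is $|a|^{1/2}\Phi(r/a,a)$, and this vanishes for $|a|<\rho$. The same holds for $f^1$, with $(\cF_N\Phi)(a/r,a)$. Hence
\begin{equation}\label{eq:periodic}
f^0\text{ and }f^1\text{ are invariant under translation by }r\cO .
\end{equation}

Suppose that $f^0$ and $f^1$ are supported on $r\cO$. Then they are constant there, and their Fourier transforms are constant on $r^{-1}\cO$. So $\Phi(1)$ or $(\cF_N\Phi)(1)$ is nonzero on $|a_1|=\rho$. These two functions are equal by Lemma~\ref{lem:conductor}. By the hypothesis of the theorem, we conclude that
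\begin{equation}\label{eq:small}
\text{if $f^0$ and $f^1$ are supported on $r\cO$, then $\rho<1$.}
\end{equation}

\smallskip\emph{The case $N=3$.} Put $D=s^2-\frac14$ and $l=\lfloor\vF(D)/2\rfloor$. By \eqref{eq:m}, for fixed $s$ there is a nonzero polynomial $P$ with
\[
P(\zeta^{-1})\,\Psi^1=\zeta^{2\vF(s)-2l}\,P(\zeta)\,\Psi^0 .
\]
The exponents of $\zeta$ on the left are at most $\vF(s)-\vF(r)$. Those on the right are at least $\vF(s)+\vF(r)-2l$. So $\Psi^0$ and $\Psi^1$ vanish unless $l\ge\vF(r)$, that is, unless $|D|\le\rho^2$.

If $\rho\ge1$, this set is $r\cO$, which contradicts \eqref{eq:small}. If $\rho<1$, it consists of two balls of radius $\rho^2$ around $\pm\frac12$. It contains no coset of $r\cO$, which contradicts \eqref{eq:periodic}.

\smallskip\emph{The case $N\ge4$.} Put $\Psi_s=\psi(a_2/s)\Psi^0(\cdot,s)\in\ell^2(H_n^+)$. By the recursion,
\[
\cF_n\Psi_s=\psi(-a_2/s)\,\Psi^1(\cdot,s)
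\]
for almost every $s$. For $|s|\ge\rho$, the function $\Psi_s$ is therefore unramified. For $|s|>\rho$ it also vanishes at $t=1$, so it is zero by Lemma~\ref{lem:conductor}. Thus $f^0$ and $f^1$ are supported on $r\cO$, and $\rho<1$ by \eqref{eq:small}.

Let $\varphi^0,\varphi^1\in H_n^+$ be the constant values of $f^0,f^1$ on $r\cO$. For $|s|=\rho$, Lemma~\ref{lem:conductor} applied to $\Psi_s$ gives
\[
\psi(2a_2/s)\,\varphi^0=\varphi^1 .
\]
This holds for almost every such $s$, hence for all of them by continuity. In particular $\varphi^0\ne0$. The right side does not depend on $s$. Since $p\ne2$, the differences of the numbers $2/s$ fill $r^{-1}\cO$. Hence $\varphi^0$ is supported on $|a_2|\le\rho<1$.

The operators $\cT$ and $\cT'$ preserve $|ta_1|$ and $|a_1/t|$ respectively, and they do not affect $a'$. So $\Psi_s$ has bounded support. For almost every $s$ with $|s|=\rho$, the function $\Psi_s$ is thus a nonzero counterexample to the theorem for $N-2$. The theorem follows by induction.
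\end{proof}

\subsection{Proof of Theorem~A}

We first treat the unit element, by induction on $N$. For $N\le2$ we have $\phi_{\GL,N}=\phi_{\cl,N}$ by Lemma~\ref{lem:descent}. For $N\ge3$ put
\[
\Phi=\Phi_{\GL,1}-\Phi_{\cl,1}.
\]
By Lemma~\ref{lem:series}, it is unramified with bounded support. Its value at $t=1$ is $\phi_{\GL,N}-\phi_{\cl,N}$. This vanishes on $|a_1|\ge1$, by Lemma~\ref{lem:descent} and the induction hypothesis. Theorem~\ref{thm:uncert} gives $\Phi=0$, and so $J_{\GL}(1)=J_{\cl}(1)$.

Now suppose that $J_{\GL}(h)=J_{\cl}(h)$ for some $h\in\Hk$. Then $\Phi_{\GL,h}-\Phi_{\cl,h}$ is unramified and vanishes at $t=1$. By Lemma~\ref{lem:conductor} it is zero. So $J_{\GL}(h_kh)=J_{\cl}(h_kh)$ for every $k$. The identity therefore holds for all polynomials in the $h_k$, that is, for all $h$ whose Satake transform is a symmetric polynomial.

A general $h$ becomes of this form after translation by a power of $\varpi^2 1_N$. This scalar lifts to the center of the cover, so it acts trivially on $\Omega_N$. It also acts trivially on each $\Pi_z$. Hence $J_{\GL}(h)=J_{\cl}(h)$ in $H_N$ for every $h\in\Hk$. Both sides are locally constant, so they agree at every point of $T_N$. \qed

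\appendix
\section{The cases $N=2$ and $N=3$}\label{app}

\subsection{The general linear side}\label{app:GL}

We prove Theorem~\ref{thm:compat}(i) for $N=2,3$.

\subsubsection{The case $N=2$}

For $w=v\otimes\overline{v'}$ put
\[
w_E(x+x'\sqrt\tau,\,d)=v(x,d)\,\overline{v'(x',\tau d)} .
\]
Then $O_{\GL}w(k/\bar k)=w_E(k,1/k\bar k)$. The group $\SL_2(F)$ acts on $w_E(\cdot,d)$ by the Weil representation of the form $d\,k\bar k$, whose Weil index is $\eta(d)$. The matrix $\diag(1,a)$ acts by $w_E\mapsto|a|^{-1/2}w_E(k,d/a)$.

Write $d(t)=\diag(t,t^{-1})\diag(1,t)$ and $\smat{0&1\\t&0}=\diag(1,-t)\smat{0&1\\-1&0}$. With $d=-1/(t\,k\bar k)$, we get
\begin{align*}
O_{\GL}Z_0(w)(t,k/\bar k)&=\eta(t)|t|^{1/2}\,w_E(k,t/k\bar k),\\
O_{\GL}\widetilde Z_0(w)(t,k/\bar k)&=\eta(t)|t|^{-1/2}|d|\int_Ew_E(k',d)\,\psi\bigl(d\tr(k'\bar k)\bigr)\,dk' .
\end{align*}
The substitution $k'=-tkx$ turns the second expression into
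\[
\int_E\psi(\tr x)\,|x\bar x|^{-1/2}\;O_{\GL}Z_0(w)\bigl(-t\,x\bar x,\ kx/\overline{kx}\bigr)\,dx .
\]
By Lemma~\ref{lem:JPSS}, this proves $O_{\GL}\cG_2=\cF_2O_{\GL}$ on a dense subspace, and hence everywhere.

\subsubsection{The case $N=3$}

Twisting $\theta_3$ by an unramified unitary character does not change $O_{\GL}$. So we may assume that $\theta_1$ is trivial on $\bs(F^\times)$. As in \S\ref{ss:GL}, put $Z=Z_1(\pi w)$ and $\widetilde Z=\widetilde Z_1(\pi w)$. Then
\[
Z(t)=|t|^{-1/2}\int[gw]\,dx,\qquad\widetilde Z(t)=|t|^{1/2}[g'w],
\]
where $g=\bs\diag\left(\smat{0&t\\1&x},1\right)$ and $g'=\bs\diag\left(1,\smat{0&1\\t&0}\right)$.

\smallskip\noindent\emph{The cocycle.} For $X\neq0$ we have
\begin{align*}
\smat{a&X\\0&1}\smat{0&t\\1&x}&=\smat{1&0\\1/X&1}\smat{1&0\\0&-at/X}\smat{X&at+xX\\0&1},\\
\smat{0&1/t\\1&0}\smat{1&X\\0&a}&=\smat{1&a/t\\0&X}\smat{-a/tX&0\\0&1}\smat{1&0\\1/X&1}.
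\end{align*}
Apply $\bs$ to each factor. By \eqref{eq:kubota}, the first identity acquires the sign $(X,-at/X)$ and the second the sign $(X,-a/tX)$. Both are equal to $(X,at)$. Lemma~\ref{lem:model} now gives
\begin{equation}\label{eq:rankone}
\begin{aligned}
(gv)(a,X)&=(X,at)\,|at/X|^{1/2}\,v(X,at+xX),\\
(g'v)[X,a]&=\pm(X,at)\,|a/tX|^{1/2}\,v[a/t,X],
\end{aligned}
\end{equation}
where the sign $\pm$ depends only on $t$.

\smallskip\noindent\emph{The scalar $\kappa$.} We claim that $\kappa(a)=|a|^{1/2}\gamma_\psi(a)$. From its definition, $\kappa$ is $1$ on units and satisfies $\kappa(ab)=\kappa(a)\kappa(b)(a,b)$. So it suffices to treat $\vF(a)=1$.

For a unit $X$ and $a\in\cO$, we have $v^\circ(X,a)=v^\circ[a,X]=1$. Apply \eqref{eq:rankone} to $v^\circ$ with $t=1$ and $x=0$, and fix the signs by evaluating at $a=X=1$. We get
\[
v^\circ(a,X)=v^\circ[X,a]=(X,a)|a|^{1/2}.
\]
For $\vF(a)=1$, the function $v^\circ(a,\cdot)$ is a function on $\cO/\varpi\cO$. Lemma~\ref{lem:model}(c) and \eqref{eq:weil} then give, for every unit $X$,
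\[
(X,a)|a|^{1/2}=\kappa(a)\bigl(v^\circ(a,0)+\gamma_\psi(-a)(X,a)\bigr).
\]
Taking both values of $(X,a)$ proves the claim.

\smallskip\noindent\emph{The transform.} Put $s^\pm=s\pm\frac12$ and $D=s^+s^-$. For $w\in\Omega_3^{\op}$, viewed as a function of two rows, put
\[
\varphi(s,r)=\int_Fw\bigl((s^+,r+xs^+),\ (s^-,r+xs^-)\bigr)\,dx .
\]
Since $(s^+,-s^-)=1$, we have $\gamma_\psi(s^+)\overline{\gamma_\psi(s^-)}=\gamma_\psi(-D)$. So for $w=v\otimes\overline{v'}$, Lemma~\ref{lem:model}(c) gives
\[
v[y,s^+]\,\overline{v'[y,s^-]}=\gamma_\psi(-D)\,|D|^{-1/2}\int\varphi(s,r)\,\psi(yr/D)\,dr .
\]
Insert \eqref{eq:rankone} into the two formulas \eqref{eq:p}. We obtain
\begin{align*}
O_{\GL}Z(t,a)&=|t|^{1/2}\int(D,at)\,|D|^{-1/2}\,\varphi(s,at)\,\psi(-s/a)\,ds,\\
O_{\GL}\widetilde Z(t,a)&=|t|^{-1/2}\iint(D,at)\,\gamma_\psi(-D)\,|D|^{-1}\,\varphi(s,r)\,\psi\Bigl(\frac{ar}{tD}+\frac sa\Bigr)\,dr\,ds .
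\end{align*}
The first expression is $\cT\Psi$, where
\[
\Psi(t,s)=|t|^{1/2}|s|\,|D|^{-1/2}(D,ts)\,\varphi(s,ts).
\]
In the second put $x=ar/tD$ and use $\gamma_\psi(-D)(D,D)=\gamma_\psi(D)$. It becomes $\cT'\Psi'$, where
\[
\Psi'(t,s)=\gamma_\psi(D)\int(D,x)\,\psi(x)\,|x|^{1/2}\,\Psi(txD/s^2,s)\,d^\times x .
\]
If $\vF(D)$ is even, the character $(D,\cdot)$ is unramified and \eqref{eq:tate} applies. If $\vF(D)$ is odd, only the shell $\vF(x)=-1$ survives averaging over units. It contributes the constant $\gamma_\psi(D)(D,\varpi)\gamma_\psi(\varpi)=\gamma_\psi(D\varpi)=1$. In both cases
\[
\Psi'^\natural=\chi(s^2)\,\fm(D)\,\Psi^\natural .
\]

Finally, choose $w$ supported on pairs of linearly independent rows. The resulting $\Psi^\natural$ are dense, because $\varphi$ can be any test function on $\{rD\ne0\}$. The vector $gw$ is again supported on independent pairs. An independent pair with difference $(0,1)$ has nonzero first coordinate. So $Z(t)\in[\Omega_3^{\op}]$, and Step~4 of the proof of Proposition~\ref{prop:GLrec} gives $O_{\GL}\cG_3=\cF_3O_{\GL}$.

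\subsection{The classical side}\label{app:cl}

We prove Proposition~\ref{prop:clrec} for $N=2,3$.

\subsubsection{The case $N=2$}

Here $\cV_2=H_2$, and we take $\cU_2=\cF_2$. Part (b) is trivial. The isometry $-\mathsf c\,r_{\omega,y}$ is multiplication by $\bar\omega/\omega$. In the integral defining $\cF_2$, write $x=\lambda\bar\omega/4$ with $\lambda=\tr x$. This gives the absolutely convergent expression
\[
(\cF_2W)(t)=\int_F\psi(\lambda)\,(\sR_2W)(t\lambda^2)\,d\lambda,\qquad\text{that is,}\qquad
\cF_2W=\Bigl((1-q^{-1})\sum_{j\ge0}q^{-j}\zeta^{-2j}-\zeta^2\Bigr)\sR_2W .
\]
Multiplying by $1-q^{-1}\zeta^{-2}$ gives (a).

\subsubsection{The case $N=3$}

Write $W(t;a,c)=|a|W(t,\sw(a)\su(0,c))$. In Lemma~\ref{lem:gauss} put $Y=aby$. Then $-x^2/y'=Y(1/a+1/b)^2$, and
\[
(\sR_3W)(t;a,c)=\iint\psi\Bigl(\frac Y4\Bigl(\frac1a+\frac1b\Bigr)^2\Bigr)\Bigl|\frac Y{ab}\Bigr|^{1/2}W\Bigl(\frac{tY}{ab};\,b,\,c+\frac1Y\Bigr)\,d^\times b\,d^\times Y .
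\]
Take the Fourier transform in $c$. On the component $\psi(\xi c)$, the translation by $1/Y$ is multiplication by $\psi(\xi/Y)$. We define $\cU_3$ on this component by
\[
\cT'\circ\chi(s^2)\,\fm(s^2-\xi)\circ\cT^{-1}.
\]
This is a unitary family, strongly continuous in $\xi$. It equals $\cF_3$ at $\xi=\frac14$ and $\cF_3^1$ at $\xi=0$. The Fourier transform of $\vartheta\mathbf 1_{\Gamma_k}$ concentrates at $\frac14$ or at $0$ as $k\to\infty$. This proves (b).

For (a), we use the Gaussian integral
\[
|Y|^{1/2}\psi(Yp^2/4)=\gamma_\psi(Y)\int_F\psi(sp-s^2/Y)\,ds,
\]
which stabilizes on large balls. Put $D=s^2-\xi$. The Gaussian integral shows that for fixed $Y$ the integral over $b$ is the operator
\[
\cT'\circ\gamma_\psi(Y)\,\psi(-D/Y)\,\chi(s^2/Y)\circ\cT^{-1}.
\]
Integrate over $|\vF(Y)|\le k$ and put $x=-D/Y$. The middle factor becomes
\[
\chi(s^2/D)\sum_{|j-\vF(D)|\le k}c_j\zeta^j,\qquad c_j=\int_{\vF(x)=j}\gamma_\psi(-Dx)\,\psi(x)\,d^\times x .
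\]
By \eqref{eq:weil}, $c_j=0$ for $j<-1$. For $j\ge0$, we have $c_j=1-q^{-1}$ if $j\equiv\vF(D)\bmod2$, and $c_j=0$ otherwise. Finally $c_{-1}=(D,\varpi)q^{-1/2}$ if $\vF(D)$ is even, and $c_{-1}=-q^{-1}$ if $\vF(D)$ is odd. Hence, as a formal series,
\[
(1-\zeta^2)\sum_jc_j\zeta^j=\begin{cases}\bigl(1-(D,\varpi)q^{-1/2}\zeta\bigr)\bigl(1+(D,\varpi)q^{-1/2}\zeta^{-1}\bigr),&\vF(D)\text{ even},\\ \zeta-q^{-1}\zeta^{-1},&\vF(D)\text{ odd}.\end{cases}
\]
In both cases this is $(1-q^{-1}\zeta^{-2})\chi(D)\fm(D)$.

The truncated sums, multiplied by $1-\zeta^2$, are uniformly bounded. For fixed $D$ and large $k$ they differ from this limit by a single monomial, whose degree tends to infinity with $k$. So the truncations of $\sR_3(1-\zeta^2)W$ converge weakly to $(1-q^{-1}\zeta^{-2})\cU_3W$. They also converge pointwise to $\sR_3(1-\zeta^2)W$. This proves (a).

\end{document}
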